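\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
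\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\title[K-polystability for generic polarizations]{Uniqueness of K-polystable degenerations and reductivity for generic polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K-polystable degenerations of Fano varieties are unique and have reductive automorphism groups, and the same has been expected for arbitrary polarizations. We prove both statements for klt varieties of any dimension when the polarization avoids a nowhere dense subset of the ample cone, together with an algebraic version of Calabi's structure theorem. We also give a smooth K-polystable $3$-fold with non-reductive automorphism group, so the exceptional subset cannot be ignored.
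\end{abstract}

\maketitle

\section{Introduction}

Two theorems govern the local structure of the moduli space of K-polystable Fano varieties. Blum and Xu \cite{BX} show that a family over a punctured curve has at most one K-polystable limit. Alper, Blum, Halpern-Leistner and Xu \cite{ABHX} show that a K-polystable Fano variety has reductive automorphism group, which is the algebraic counterpart of Matsushima's theorem \cite{Ma}. Both rest on the finite generation of an algebra attached to two families with the same general fiber. For other polarizations, the following is a basic problem (see \cite[\S1.1]{Ha} for (1), and \cite{CD,ACC} for (2)):

\begin{ques}\label{ques}
(1) Is a K-polystable limit of a family of polarized varieties unique?
(2) If $(X,L)$ is K-polystable, is $\Aut(X,L)$ reductive?
\end{ques}

Hattori \cite{Ha} proves (1) for specially K-stable varieties and for cscK manifolds with discrete automorphism group, and points out that the filtration of \cite{BX} might not be finitely generated in general. Dervan and Reboulet \cite{DR} obtain finiteness and reductivity results from uniform stability with respect to arcs. For uniformly K-polystable manifolds, (2) follows from the existence of cscK metrics \cite{Tr}. However, uniformity is a real restriction according to Liu's counterexample to the Yau--Tian--Donaldson conjecture \cite{Liu}. Without it, (2) is verified for smooth Fano $3$-folds with any polarization by Abban, Cascini and Cheltsov \cite{ACC}, using their classification.

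In this paper we answer both questions for generic polarizations, with no uniformity assumption. Let $0\in C$ be a pointed smooth affine curve, which we shrink freely, and let $t$ generate the ideal of $0$. A \emph{family} is a flat projective morphism $W\to C$ from a normal variety with $K_W$ $\Q$-Cartier, together with a relatively ample $\Q$-line bundle.

\begin{thm}\label{thm_A}
Let $(W,L)$ and $(W',L')$ be families which are identified over $C\setminus\{0\}$, and whose central fibers $X$ and $X'$ are klt varieties. Assume that for some $\varepsilon>0$, both $(X,L-sK_X)$ and $(X',L'-sK_{X'})$ are K-semistable for all rational $s\in[0,\varepsilon]$. Then
\[
\bigoplus_{k\in r\N}\ \bigoplus_{p\in\Z}\ H^0(W,kL)\cap t^pH^0(W',kL')
\]
is finitely generated for sufficiently divisible $r$. It induces normal test configurations of $(X,L)$ and $(X',L')$ with Donaldson--Futaki invariant zero, whose polarized central fibers are reduced and isomorphic. In particular:
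\begin{enumerate}
\item if $(X,L)$ and $(X',L')$ are K-polystable, they are isomorphic;
\item if $(X,L)$ is K-stable, the identification extends to an isomorphism $W\simeq W'$.
\end{enumerate}
\end{thm}

For automorphism groups we allow relative K-stability, and obtain the structure which Calabi \cite{Ca} found for extremal manifolds. We write $\xi(L)$ for the extremal vector field (see Subsection \ref{subsec_rel}).

\begin{thm}\label{thm_B}
Let $(X,L)$ be a polarized klt variety and $T$ a maximal torus of $\Aut^0(X,L)$. Assume that, relative to $T$, the pair $(X,L)$ is K-polystable and $(X,L-sK_X)$ is K-semistable for all rational $s\in[0,\varepsilon]$, where $\varepsilon>0$. Then the vector fields $\xi(L-sK_X)$ have non-negative eigenvalues on $\Lie\Aut^0(X,L)$, and their common centralizer in $\Aut^0(X,L)$ is reductive.
\end{thm}

If $K_X$ is proportional to $L$, the conditions for $s>0$ are automatic, and we recover the two theorems quoted above. In general, they can fail for all $\varepsilon$ only on the boundary of the semistable locus, which is nowhere dense by Lemma \ref{lem_closed}. Thus Theorem \ref{thm_A} answers Question \ref{ques} (1) for generic polarizations, and for (2) we have:

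\begin{cor}\label{cor_generic}
Let $X$ be a projective klt variety and $V\subset\operatorname{Pic}(X)_\Q$ a finite dimensional subspace containing $K_X$. For all ample $L\in V$ outside a closed nowhere dense subset, the following holds. If $(X,L)$ is K-polystable relative to a maximal torus, then $\xi(L)$ has non-negative eigenvalues and reductive centralizer. If $(X,L)$ is K-polystable, then $\Aut(X,L)$ is reductive.
\end{cor}

Without genericity, the answer to Question \ref{ques} (2) is negative.

\begin{thm}\label{thm_C}
There exists a K-polystable smooth polarized $3$-fold $(X,L)$ with $\Aut^0(X,L)\simeq\G_a\rtimes\G_m$. Moreover, the finite generation in Theorem \ref{thm_A} fails in general if K-semistability is assumed only for $s=0$.
\end{thm}

The idea for Theorem \ref{thm_A} is to move the polarization in the direction of the canonical class. We approximate the filtration of \cite{BX} for $L-\varepsilon K_X$ by a test configuration, and carry it to $L$ by taking adjoint models. The derivative of its energy is the non-Archimedean Mabuchi functional, so the energy does not decrease. The energies of the filtrations of $X$ and $X'$ add up to zero, and this forces the algebra to be an adjoint ring. Variations in the canonical direction appear in \cite{LX} for Fano varieties, and the description of the Mabuchi functional as a derivative of volumes is due to \cite{DL,Li,BJ}. We make no claim about the K-semistability of the common central fiber in general.

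Section \ref{sec_K} fixes notation and treats adjoint test configurations. Theorem \ref{thm_A} is proved in Section \ref{sec_fam}, Theorem \ref{thm_B} in Section \ref{sec_aut}, and Theorem \ref{thm_C} in Section \ref{sec_ex}. The base field is $\C$. Degrees of sections are always taken sufficiently divisible. A \emph{valuation over} a variety means $\ord_P$ for a prime divisor $P$ over it, and $A$ denotes log discrepancies.

\section{K-stability and adjoint test configurations}\label{sec_K}

In this section, $X$ is a projective klt variety of dimension $n$ and $L$ is an ample $\Q$-line bundle. We set $R_k=H^0(X,kL)$, $R=\bigoplus_kR_k$ and $N_k=\dim R_k$.

\subsection{K-stability}\label{subsec_K}

A \emph{filtration} $F$ of $R$ is decreasing, $\Z$-indexed, multiplicative and linearly bounded. Put $F(\sigma)=\max\{p\mid\sigma\in F^pR_k\}$ for $0\neq\sigma\in R_k$, and
\[
\Rees(F)_k=\bigoplus_pF^pR_k\,x^{-p},\qquad \wt_F(k)=\sum_pp\dim\gr_F^pR_k,\qquad E(F)=\lim_k\frac{\wt_F(k)}{kN_k}.
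\]
The limit exists. If $F^{(m)}$ is the filtration generated by $F^\bullet R_m$, then
\begin{equation}\label{eq_fujita}
\lim_mE(F^{(m)})=E(F)
\end{equation}
by Fujita approximation for filtered linear series \cite{BC}.

A finitely generated $F$ corresponds to an ample test configuration $(\cX,\cL)=(\Proj\Rees(F),\cO(1))$ over $\A^1$, with central fiber $\cX_0=\Proj\gr_FR$. Its Donaldson--Futaki invariant is defined by $\wt_F(k)/(kN_k)=E(F)-\DF(F)/(2k)+O(k^{-2})$.

\begin{defn}
$(X,L)$ is \emph{K-semistable} if $\DF\geq0$ for all normal ample test configurations. It is \emph{K-polystable} (resp.\ \emph{K-stable}) if moreover equality holds only for those induced by a one-parameter subgroup of $\Aut(X,L)$ (resp.\ by the trivial subgroup).
\end{defn}

We use the following facts from \cite[Sections 3 and 7]{BHJ}. Let $(\bar\cX,\bar\cL)\to\PP^1$ be the canonical compactification. Then $E(F)=\bar\cL^{n+1}/((n+1)L^n)$. Normalization does not increase $\DF$, and preserves it exactly when $\cX$ is regular in codimension one. For normal $\cX$, the non-Archimedean Mabuchi functional is
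\[
M(F)=\frac{K^{\log}_{\bar\cX/\PP^1}\cdot\bar\cL^n}{L^n}-\frac{nK_X\cdot L^{n-1}}{L^n}E(F),\qquad K^{\log}_{\bar\cX/\PP^1}=K_{\bar\cX/\PP^1}+\cX_{0,\mathrm{red}}-\cX_0 .
\]
We have $M\leq\DF$, with equality exactly when $\cX_0$ is reduced. Normalized base change of degree $d$ multiplies $M$ by $d$, and makes $\cX_0$ reduced for suitable $d$. Hence K-semistability implies $M\geq0$.

\subsection{Relative K-stability}\label{subsec_rel}

The group $\Aut^0(X,L)$ is the maximal connected affine subgroup of $\Aut(X)$, so it does not depend on $L$. Let $T$ be a maximal torus of it. For a $T$-invariant filtration $F$, take a basis of $R_k$ adapted to $F$ and consisting of $T$-eigenvectors, with $F$-weights $p_i$ and $T$-weights $\chi_i$. Let $\bar\chi$ be the mean of the $\chi_i$. For a rational cocharacter $\xi$ of $T$, set
\[
\langle F,\xi\rangle_k=\frac1{k^2N_k}\sum_ip_i\,(\chi_i-\bar\chi)(\xi).
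\]
For a test configuration this has a limit $\langle F,\xi\rangle$, which is unchanged by normalization. On the test configurations induced by cocharacters of $T$, this pairing is positive definite. The \emph{extremal vector field} $\xi(L)$ is the unique $\xi$ such that $\DF+\langle\cdot,\xi\rangle$ vanishes on them.

K-semistability and K-polystability \emph{relative to $T$} are defined by using $\DF+\langle\cdot,\xi(L)\rangle$ on $T$-equivariant test configurations \cite{Sz}. By base change, relative K-semistability implies $M+\langle\cdot,\xi(L)\rangle\geq0$. If $(X,L)$ is K-semistable (resp.\ K-polystable), then $\xi(L)=0$ and it is also relatively so.

\begin{lem}\label{lem_closed}
Let $V\subset\operatorname{Pic}(X)_\Q$ be a finite dimensional subspace. On the ample cone of $V$, the map $L\mapsto\xi(L)$ is continuous, and K-semistability and relative K-semistability are closed conditions.
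\end{lem}

\begin{proof}
By equivariant Riemann--Roch, $\DF$ and $\langle\cdot,\cdot\rangle$ on a fixed model are quotients of polynomials in the linearized polarization by powers of $L^n$. This gives the continuity. Suppose that a normal test configuration of $(X,L)$ has negative (relative) invariant. Pull it back to a normal equivariant model dominating $X\times\A^1$, which does not change the invariant, and perturb it to an ample one. Adding the pullback of $L'-L$, we get an ample test configuration of $(X,L')$ with negative invariant for all $L'$ near $L$.
\end{proof}

\subsection{Adjoint test configurations}

Assume that $L_s=L_0+sK_X$ is ample for $s\in[0,1]$. Let $x$ be the coordinate of $\A^1$. Let $\fa\subset\cO_{X\times\A^1}$ be a $\G_m$-invariant ideal containing a power of $x$, such that $\fa\otimes\cO(mL_0)$ is globally generated. For rational $s\in[0,1]$, define a filtration $G_s$ of the section ring of $L_s$ by
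\begin{equation}\label{eq_G}
\Rees(G_s)_k=\Bigl\{\sigma\in H^0(X\times\A^1,kL_s)\Bigm|\frac{w(\sigma)}k\geq\frac{w(\fa)}m-sA_{X\times\A^1,\,X\times0}(w)\text{ for all }w\Bigr\},
\end{equation}
where $w$ runs over the valuations over $X\times\A^1$.

\begin{lem}\label{lem_adjoint}
Each $G_s$ defines a normal ample test configuration of $(X,L_s)$. The function $s\mapsto E(G_s)$ extends to a $C^1$ function on $[0,1]$, whose derivative at a rational $s>0$ is $M(G_s)$.
\end{lem}

\begin{proof}
Take an equivariant log resolution $\pi:\cY\to X\times\PP^1$ of $\fa$ and $X\times0$, which is a product over $\PP^1\setminus\{0\}$. Write $\fa\cO_\cY=\cO(-mN)$ and $\Theta=\sum_{P\subset\cY_0}A_{X\times\A^1,X\times0}(P)P$, and set
\[
D_s=\pi^*L_s-N+s\Theta .
\]
Then
\begin{equation}\label{eq_theta}
\pi^*K_X+\Theta\sim_\Q K^{\log}_{\cY/\PP^1}+\Gamma^+-\Gamma^-,
\end{equation}
where $\Gamma^\pm$ are effective, horizontal and $\pi$-exceptional, and $\lfloor\Gamma^+\rfloor=0$. Since $(\cY,\cY_{0,\mathrm{red}}+\Gamma^+)$ is lc, we have $A_{X\times\A^1,X\times0}(w)\geq w(\Theta)$ for all $w$. Hence $\Rees(G_s)$ is the section ring of $D_s$ over $\A^1$. Adding a positive multiple of $\Gamma^-$ does not change this ring, because $X$ is normal.

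Over $\A^1$, the divisor $D_0$ is semiample and big, which settles the case $s=0$. For $s>0$ and small rational $\delta>0$, we have over $\A^1$
\[
s^{-1}D_s+\Gamma^-\sim_\Q K_\cY+(\cY_{0,\mathrm{red}}-\delta\cY_0)+\Gamma^++s^{-1}D_0 .
\]
The right-hand side is the log canonical class of a klt pair, and is big. By \cite{BCHM}, $G_s$ is finitely generated and its test configuration $(\cX,\cL)$ is the log canonical model. Thus $\cX$ is normal, and $\cY\dashrightarrow\bar\cX$ is a birational contraction which contracts $\Gamma^\pm$.

Fix an integer $c$ with $N\leq(c-1)\cY_0$. Then $D_s+c\cY_0$ is big on $\cY$ for all $s$. Its positive part is $\bar\cL+c\cX_0$, which is semiample because the weights of $G_s$ in degree $k$ are at least $-(c-1)k$. So
\[
E(G_s)+c=\frac{\vol(D_s+c\cY_0)}{(n+1)L_s^n}.
\]
By \cite{BFJ}, the volume is $C^1$ on the big cone, and its differential is $n+1$ times the $n$-th positive intersection product. By \eqref{eq_theta} and the projection formula, the derivative of the numerator is therefore $(n+1)K^{\log}_{\bar\cX/\PP^1}\cdot(\bar\cL+c\cX_0)^n$. Since $M$ is invariant under adding $c\cX_0$, the quotient rule gives the assertion.
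\end{proof}

\section{Finite generation}\label{sec_fam}

Let $(W,L_0)$ and $(W',L'_0)$ be families identified over $C\setminus\{0\}$, with klt central fibers $X$ and $X'$ of dimension $n$. Assume that $L_s=L_0+sK_W$ and $L'_s=L'_0+sK_{W'}$ are relatively ample for $s\in[0,1]$. By inversion of adjunction, we may assume that $(W,X)$ and $(W',X')$ are plt. No stability is assumed until the proof of Theorem \ref{thm_A}.

The modules $V_{s,k}=H^0(W,kL_s)$ and $V'_{s,k}=H^0(W',kL'_s)$ agree after inverting $t$. Following \cite{BX,ABHX}, consider the surface $S=\{xy=t\}\subset C\times\A^2$ and the $\cO(S)$-algebra
\[
\cR_s=\bigoplus_k\cR_{s,k},\qquad\cR_{s,k}=\bigoplus_{p\in\Z}(V_{s,k}\cap t^pV'_{s,k})\,x^{-p}.
\]
Let $F_s^p\subset H^0(X,kL_s)$ be the image of $V_{s,k}\cap t^pV'_{s,k}$, and define $F'_s$ on $X'$ symmetrically. By the elementary divisor theorem,
\begin{equation}\label{eq_two}
\cR_s/y\cR_s=\Rees(F_s),\qquad\cR_s/x\cR_s\simeq\Rees(F'_s),\qquad\wt_{F_s}(k)+\wt_{F'_s}(k)=0 .
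\end{equation}
Most of this section is devoted to the following statement.

\begin{prop}\label{prop_main}
For divisible $m$ and rational $s\in[0,1]$, there are normal ample test configurations $G_{m,s}$ of $(X,L_s)$, which are $T$-equivariant if $F_0$ is $T$-invariant, such that:
\begin{enumerate}
\item $E(G_{m,s})$ extends to a $C^1$ function $E_m(s)$, and $E_m'(s)=M(G_{m,s})$ for rational $s>0$;
\item $\liminf_mE_m(0)\geq E(F_0)$;
\item $G_{m,s}\subset F_s$ for $s>0$;
\item if $\lim_mE_m(1)=E(F_1)$, then $\cR_1$ is finitely generated and $\Proj\cR_1$ is Cohen--Macaulay.
\end{enumerate}
\end{prop}

\subsection{The construction}

Let $e=\ord_{X'}$, regarded as a valuation over $W$. There is a rational number $c_s$ such that $f\in V_{s,k}[t^{-1}]$ lies in $t^pV'_{s,k}$ if and only if $e(f)\geq p+kc_s$. Here $e(f)$ is computed in a local trivialization on $W$. A local generator of $kK_W$, viewed as a pluricanonical form on $W'$, has order $k(A_W(e)-1)=kA_{W,X}(e)$ along $X'$. Hence
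\[
c_s=c_0-sA_{W,X}(e).
\]
The same holds with $W$ and $W'$ exchanged. Replacing $L'_0$ by $L'_0-cX'$ shifts all the $F_s$ by one constant, which does not affect Proposition \ref{prop_main}. Taking $c$ large, we may assume that $c_s\geq0$ and $V'_{s,k}\subset V_{s,k}$ for all $s$ and $k$.

Let $Y=W\times_CS$ and $Z=\{y=0\}\simeq X\times\A^1$. The hypersurface $Y\subset W\times\A^2$ is Cohen--Macaulay and regular in codimension one, hence normal, and $K_Y$ is equivalent to the pullback of $K_W$. The pair $(Y,Z)$ is plt, by inversion of adjunction and since $Y\setminus Z\simeq W\times\G_m$. For a valuation $w$ over $Y$, put
\[
A(w)=A_Y(w)-w(x)-w(y),\qquad\text{so that}\qquad A(w)+w(x)=A_{Y,Z}(w)\geq0 .
\]
Let $v$ be the order along $\{x=0\}\subset W'\times_CS$, that is, $v(\sum f_px^{-p})=\min_p(e(f_p)-p)$. Wedging with $dx/x$ identifies the pullback of $K_W+X$ with $K_Y+\ddiv(xy)$, and similarly for $W'$. So $A(v)=A_{W,X}(e)$. In summary,
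\begin{equation}\label{eq_R}
\cR_{s,k}=\{f\in H^0(Y,kL_s)\mid v(f)\geq kc_s\},\qquad c_s=c_0-sA(v),\qquad v(x)=1,\quad v(y)=0 .
\end{equation}

Let $\fb_m\subset\cO_Y$ be the base ideal of $\cR_{0,m}$. Put $b_m(w)=w(\fb_m)/m$ and $b(w)=\inf_mb_m(w)=\lim_mb_m(w)$. Since $x^{mc_0}\in\fb_m$, we have
\begin{equation}\label{eq_b}
b_m(w)\leq c_0w(x),\qquad b_m(v)=c_0 .
\end{equation}
We define $G_{m,s}$ by \eqref{eq_G} with $\fa=\fb_m\cO_Z$, which is the base ideal of $\Rees(F_0)_m$. The equivariance is then clear, and (1) is Lemma \ref{lem_adjoint}. Since $G_{m,0}$ contains $F_0^{(m)}$, (2) follows from \eqref{eq_fujita}.

\subsection{Extension of sections}

The next lemma implies (3). Its proof is an algebraic form of the iteration used for $L^{2/m}$ extension in \cite{BP,PT}.

\begin{lem}\label{lem_ext}
For $s>0$, every $\sigma\in\Rees(G_{m,s})_k$ is the restriction of some $f\in\cR_{s,k}$ such that
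\begin{equation}\label{eq_ext}
w(f)\geq k\bigl(b_m(w)-sA(w)\bigr)-\tfrac12w(x)\quad\text{for all $w$ over $Y$.}
\end{equation}
\end{lem}

\begin{proof}
We may assume $\sigma\neq0$. Put $\kappa=ks\geq1$ and $\psi(w)=b_m(w)/s+w(x)$. Call an extension $f\in H^0(Y,kL_s)$ of $\sigma$ \emph{$\theta$-good} if
\[
w(f)/\kappa+A_{Y,Z}(w)\geq\theta\psi(w)\quad\text{for all }w .
\]
Extensions exist by ampleness, and every extension is $0$-good. We claim that if $f$ is $\theta$-good and $\tau\in(\theta,1)$ is rational, then there is a $(\theta+(\tau-\theta)/\kappa)$-good extension.

Take a log resolution $\mu:\tilde Y\to Y$ of $Z$, $x\fb_m$ and $\ddiv f$. Let $\tilde Z$ be the strict transform of $Z$ and $\Psi=\sum_P\psi(P)P$. Define $\Gamma$ by
\[
K_{\tilde Y}+\tilde Z+\Gamma=\mu^*(K_Y+Z)+\tau\Psi+(1-1/\kappa)\mu^*\ddiv f .
\]
It does not contain $\tilde Z$, and its negative part is exceptional. As $Z\sim0$ and $kL_s\sim_\Q\kappa(K_Y+L_0/s)$,
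\[
\mu^*(kL_s)-\lfloor\Gamma\rfloor-\tilde Z\sim_\Q K_{\tilde Y}+\{\Gamma\}+(\mu^*L_0/s-\tau\Psi).
\]
The last term is nef and big over $S$, because $\mu^*L_0/s-\Psi$ is semiample and $\tau<1$. By Kawamata--Viehweg vanishing, every section of $(\mu^*(kL_s)-\lfloor\Gamma\rfloor)|_{\tilde Z}$ extends to $\tilde Y$.

The coefficient of a prime divisor $P\subset\tilde Z$ in $\Gamma|_{\tilde Z}$ is
\[
1+\ord_P\sigma-\bigl(\ord_P(\sigma)/\kappa+A_Z(P)-\tau\psi_P\bigr),
\]
where $\psi_P$ is its coefficient in $\Psi|_{\tilde Z}$. By \eqref{eq_G}, $\ord_P(\sigma)/\kappa+A_Z(P)\geq\psi_P$, and the left-hand side is positive since $Z$ is klt. So the bracket is positive, and $\ddiv\sigma\geq\lfloor\Gamma\rfloor|_{\tilde Z}$ on $\tilde Z$. Hence $\sigma$ has an extension $f'\in H^0(Y,kL_s)$ with $\mu^*\ddiv f'\geq\lfloor\Gamma\rfloor$. Since $(\tilde Y,\tilde Z+\{\Gamma\})$ is lc, we obtain for all $w$
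\[
w(f')+A_{Y,Z}(w)\geq\tau\psi(w)+(1-1/\kappa)w(f)\geq\tau\psi(w)+(\kappa-1)\bigl(\theta\psi(w)-A_{Y,Z}(w)\bigr).
\]
This is the claim.

By iteration, there are $\theta$-good extensions for all $\theta<1$. Such an $f$ satisfies $w(f)\geq k(b_m(w)-sA(w))-\kappa(1-\theta)\psi(w)$. By \eqref{eq_b}, this gives \eqref{eq_ext} when $\theta$ is close to $1$. For $w=v$ it says $v(f)\geq kc_s-1/2$. Since $v(f)$ and $kc_s$ are integers, $f\in\cR_{s,k}$.
\end{proof}

\subsection{The adjoint ring}

To prove (4), put $\rho(w)=\inf\{w(g)/k\mid k>0,\ 0\neq g\in\cR_{1,k}\}\geq0$.

\begin{lem}\label{lem_lc}
If $\lim_mE_m(1)=E(F_1)$, then $b(w)-\rho(w)\leq A(w)$ for all $w$ over $Y$.
\end{lem}

\begin{proof}
For fixed $m$, let $\cT_k\subset\cR_{1,k}$ be the submodule defined by \eqref{eq_ext} with $s=1$. It is invariant under the $\G_m$-action on $S$ over $C$, so $Q_k=\cR_{1,k}/\cT_k$ is graded by $p$, with $y$ of degree one. It vanishes in degrees $p\leq-k(c_0+1)$ by \eqref{eq_b}. Hence each graded piece of $Q_k$ has dimension at most $\dim Q_k/yQ_k$. By Lemma \ref{lem_ext},
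\begin{equation}\label{eq_Q}
\dim Q_k/yQ_k\leq\dim\frac{\Rees(F_1)_k}{\Rees(G_{m,1})_k}=\bigl(E(F_1)-E_m(1)+o(1)\bigr)\frac{(L_1|_X)^n}{n!}k^{n+1}.
\end{equation}

Now fix $w$. Its restriction to $\C(W)$ is trivial or divisorial. So there are algebraically independent $u_1,\dots,u_{n+1}\in\C(W)$ such that the value of a polynomial in them is the least value of its monomials. In the divisorial case, take a uniformizer and lifts of a transcendence basis of the residue field. Write $u_i=h_i/h_0$ with $h_i\in V_{1,l}$. Let $U_d$ be $x^{dlc_1}$ times the space of forms of degree $d$ in $h_0,\dots,h_{n+1}$. Then $U_d$ lies in one graded piece of $\cR_{1,dl}$, we have $\dim U_d\geq d^{n+1}/(n+1)!$, and $w\leq Bd$ on $U_d\setminus\{0\}$ for a constant $B$ independent of $d$.

Let $0\neq g\in\cR_{1,k}$ be homogeneous, let $a\geq1$ be an integer, and put $k'=d(ak+l)$. By \eqref{eq_Q} and the assumption, we can choose $m$ so that, for all large divisible $d$, the map $U_d\to Q_{k'}$, $h\mapsto g^{ad}h$, is not injective. A non-zero element of its kernel gives
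\[
ad\,w(g)+Bd\geq d(ak+l)\bigl(b(w)-A(w)\bigr)-\tfrac12w(x).
\]
Letting $d\to\infty$ and then $a\to\infty$, we get $w(g)/k\geq b(w)-A(w)$. Since homogeneous elements span $\cR_{1,k}$, the lemma follows.
\end{proof}

The following uniform approximation is a standard use of multiplier ideals; compare \cite{BlJ}.

\begin{lem}\label{lem_unif}
For every $\delta>0$ there is $m$ such that $b_m(w)\leq b(w)+\delta A_Y(w)$ for all $w$ over $Y$.
\end{lem}

\begin{proof}
Take a projective resolution $\nu:\hat Y\to Y$ on which $v$ is a divisor. Let $J_m$ be the multiplier ideal of $(\fb_{jm}\cO_{\hat Y})^{1/j}$ for large divisible $j$. Subadditivity gives $\fb_{jm}\cO_{\hat Y}\subset J_m^j$ for all $j$ \cite[Chapter 11]{La}, so $w(J_m)\leq mb(w)$. Also $v(J_m)=mc_0$ by \eqref{eq_b}.

Fix a very ample $H$ on $\hat Y$ and put $H'=K_{\hat Y}+(n+3)H$. By Nadel vanishing and Castelnuovo--Mumford regularity over the affine base $S$, the sheaf $J_m\otimes\cO(H'+m\nu^*L_0)$ is globally generated for all $m$. Choose $m_0$ and an effective divisor $N$ with $m_0\nu^*L_0\sim H'+N$. Multiply the sections of this sheaf by $x^{m_0c_0}$ and by the section defining $N$. The results lie in $\cR_{0,m+m_0}$ by \eqref{eq_R}. Hence
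\[
w(\fb_{m+m_0})\leq mb(w)+w(N)+m_0c_0w(x).
\]
Since $Y$ is klt, the sum of the last two terms is at most a fixed multiple of $A_Y(w)$. Dividing by $m+m_0$ for large $m$, we obtain the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_main}]
Only (4) remains. Take $\delta$ with $c_0\delta<1$, and $m$ as in Lemma \ref{lem_unif}. By Lemma \ref{lem_lc} and \eqref{eq_b},
\[
b_m(w)-\rho(w)\leq(1+\delta)A_Y(w)-w(x),\qquad b_m(w)-\rho(w)\leq c_0w(x).
\]
Adding $c_0$ times the first inequality to the second, we get
\begin{equation}\label{eq_klt}
b_m(w)-\rho(w)\leq\frac{c_0(1+\delta)}{c_0+1}A_Y(w)<A_Y(w)\quad\text{for all }w .
\end{equation}

Let $\mu:\tilde Y\to Y$ be a log resolution of $x\fb_m$ on which $v$ is a divisor $P_v$. Let $P$ run over the $\mu$-exceptional divisors and the components of $\mu^*\ddiv x$. The divisor $H=\mu^*L_0-\sum b_m(P)P$ is semiample. For $P\neq P_v$, use \eqref{eq_klt} to choose a rational $\rho_P\in[0,\rho(P)]$ with $b_m(P)-\rho_P<A_Y(P)$, and set
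\[
\Gamma=\sum_{P\neq P_v}\max\{0,\,1-A_Y(P)+b_m(P)-\rho_P\}\,P .
\]
Then $(\tilde Y,\Gamma)$ is klt. Since $b_m(v)+1-A_Y(v)=c_0-A(v)=c_1$, we have
\[
K_{\tilde Y}+\Gamma+H\sim_\Q\mu^*L_1-c_1P_v-\sum_{P\neq P_v}\min\{b_m(P)+1-A_Y(P),\,\rho_P\}\,P .
\]
Each coefficient in the last sum is at most $\rho(P)$, and is non-negative if $P$ is not exceptional. By \eqref{eq_R}, the section ring of this divisor is therefore exactly $\cR_1$. Thus $\cR_1$ is the log canonical ring of a klt pair of general type over $S$, and is finitely generated by \cite{BCHM}. The log canonical model underlies a klt pair, so it is Cohen--Macaulay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Take $\varepsilon$ small and rational, and set $L_0=L/\varepsilon-K_W$, $L'_0=L'/\varepsilon-K_{W'}$. Then $(X,L_s)$ is K-semistable for all rational $s\in[0,1]$, so $E_m$ is non-decreasing. By Proposition \ref{prop_main},
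\[
E(F_1)\geq\limsup_mE_m(1)\geq\liminf_mE_m(1)\geq\liminf_mE_m(0)\geq E(F_0).
\]
By symmetry $E(F'_1)\geq E(F'_0)$. Since $E(F'_s)=-E(F_s)$ by \eqref{eq_two}, all these are equalities. Hence $\cR_1$ is finitely generated.

The test configurations of $F_1$ and $F'_1$ are the Cartier divisors $\{y=0\}$ and $\{x=0\}$ in $\Proj\cR_1$. They are Cohen--Macaulay and have the same central fiber $\{x=y=0\}$. By \eqref{eq_two}, $\DF(F_1)+\DF(F'_1)=0$. By K-semistability, both terms vanish, and so do $\DF$ and $M$ of the normalizations. By Subsection \ref{subsec_K}, both test configurations are regular in codimension one, hence normal, and their central fiber is reduced.

In case (1), both are of product type, so the central fiber is isomorphic to $(X,L)$ and to $(X',L')$. In case (2), $F_1$ is a shift of the trivial filtration. Then $V_{1,k}=t^{ck}V'_{1,k}$ for a constant $c$, and taking $\Proj$ gives $W\simeq W'$.
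\end{proof}

\section{Automorphism groups}\label{sec_aut}

Let $X$ be a projective klt variety, and let $L_s=L_0+sK_X$ be ample for $s\in[0,1]$. Let $T\subset\Aut^0(X,L_0)$ be a maximal torus, and $D\neq0$ a nilpotent element of $\Lie\Aut^0(X,L_0)$ which is a $T$-eigenvector of weight $\alpha$. It generates a $\G_a$-action, which lifts uniquely to every line bundle. We apply Section \ref{sec_fam} to $W=W'=X\times\A^1$, identified over $t\neq0$ by $\exp(D/t)$. Thus, with $R_k=H^0(X,kL_s)$,
\[
F_s^pR_k=\{f(0)\mid f\in R_k[t],\ \exp(D/t)f\in t^pR_k[t]\}.
\]

\begin{lem}\label{lem_weight}
$F_s$ is the monodromy filtration of $D$: on a Jordan chain $\sigma,D\sigma,\dots,D^d\sigma$, its weights are $-d,-d+2,\dots,d$. It is $T$-invariant, $\wt_{F_s}(k)=0$, and $\langle F_s,\xi\rangle_k=\alpha(\xi)q_{s,k}$, where $\liminf_kq_{s,k}\geq q$ for a constant $q>0$ independent of $s$.
\end{lem}

\begin{proof}
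Choose a Jordan basis of $T$-eigenvectors. It defines an $\mathfrak{sl}_2$-action on $R_k$ in which $D$ is the raising operator and the semisimple element $H$ has the stated weights. The identity
\[
\begin{pmatrix}1&t^{-1}\\0&1\end{pmatrix}=\begin{pmatrix}0&1\\-1&t\end{pmatrix}\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}
\]
shows that $F^p_sR_k$ is the sum of the eigenspaces of $H$ with eigenvalue at least $p$. This gives the $T$-invariance and $\wt_{F_s}(k)=0$. Along a chain, the $T$-weight grows by $\alpha$ while the $F_s$-weight $p_i$ grows by $2$. Hence the formula holds with $q_{s,k}=\sum p_i^2/(2k^2N_k)$.

Fix a prime divisor $P\subset X$ which is not $\G_a$-invariant. Invariant sections restrict injectively to $P$, so the number of chains is at most $h^0(P,kL_s)=O(k^{n-1})$. A chain of length $l$ contributes $(l^3-l)/3$ to $\sum p_i^2$. By H\"older's inequality, $3\sum p_i^2\geq N_k^3/h^0(P,kL_s)^2-N_k$. The right-hand side has order $k^{n+2}$, with leading coefficient positive and continuous in $s$.
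\end{proof}

In other words, $F_s^p=\sum_{i-j\geq p}\operatorname{im}D^i\cap\ker D^{j+1}$. So $F_s$ combines the Loewy filtration of $\G_a$, in the sense of \cite{CD}, with its socle filtration.

\begin{lem}\label{lem_nonproduct}
Let $Z$ be the centralizer in $\Aut^0(X,L_1)$ of a subtorus $T'\subset T$, and $\mathfrak u$ the Lie algebra of the unipotent radical of $Z$. If $D\in\mathfrak u$, then $F_1$ is not induced by a one-parameter subgroup.
\end{lem}

\begin{proof}
Replace the groups by their preimages in the group of graded automorphisms of the section ring $R$ of $L_1$; this does not change $\mathfrak u$. Suppose that $F_1$ comes from a grading of $R$, with infinitesimal generator $H$. The maximal tori of the stabilizer of $F_1$ are conjugate, so we may assume that $H$ commutes with $T$. Then $H\in\Lie Z$.

By Lemma \ref{lem_weight}, $D=\sum_{j\geq2}D_j$ with $[H,D_j]=jD_j$, and $D_2^p$ maps the $(-p)$-eigenspace of $H$ in $R_k$ isomorphically onto the $p$-eigenspace. Here $D_2\in\mathfrak u$, as $\mathfrak u$ is an ideal. So $(D_2,H)$ extends uniquely to an $\mathfrak{sl}_2$-triple $(D_2,H,D_-)$ on each $R_k$. A linear map of finite dimensional $\mathfrak{sl}_2$-modules which commutes with $D_2$ and $H$ also commutes with $D_-$. Applying this to the multiplication maps and to elements of $T'$, we see that $D_-$ is a derivation lying in $\Lie Z$. Then $H=[D_2,D_-]\in\mathfrak u$ is both nilpotent and semisimple. Hence $H=0$, and $D=0$ by Lemma \ref{lem_weight}, a contradiction.
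\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Take a subinterval of $[0,\varepsilon]$ with rational endpoints, and rescale the corresponding segment of polarizations to the form $L_s=L_0+sK_X$, $s\in[0,1]$. Put $\xi_s=\xi(L_s)$. For $D$ as above, consider $u_m(s)=-E_m(s)$. Since $E(F_s)=0$, Proposition \ref{prop_main} gives $u_m\geq0$ and $u_m(0)\to0$.

For $s>0$, the total weight of $G_{m,s}$ on each $T$-eigenspace is at most that of $F_s$. Moreover $|(\chi_i-\bar\chi)(\xi_s)|\leq Bk$ with $B>0$ independent of $s$ and $k$, by Lemma \ref{lem_closed}. Hence
\[
|\langle G_{m,s},\xi_s\rangle_k-\langle F_s,\xi_s\rangle_k|\leq Bu_m(s)+o(1)\qquad(k\to\infty).
\]
By relative K-semistability,
\begin{equation}\label{eq_gronwall}
u_m'(s)=-M(G_{m,s})\leq\langle G_{m,s},\xi_s\rangle\leq Bu_m(s)+\limsup_k\alpha(\xi_s)q_{s,k}.
\end{equation}

Suppose that a weight $\alpha$ of $T$ on $\Lie\Aut^0(X,L)$ is negative on one of the extremal vector fields. An eigenvector $D$ of weight $\alpha\neq0$ is nilpotent. Choose the subinterval so that $\alpha(\xi_s)<0$ throughout. Then \eqref{eq_gronwall} gives $u'_m\leq Bu_m-c$ with $c>0$ independent of $m$. As $u_m(0)\to0$, we get $u_m(1)<0$ for large $m$, a contradiction. This proves the first assertion.

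Let $T'\subset T$ be generated by the extremal vector fields in the statement, and suppose that its centralizer is not reductive. Take a $T$-eigenvector $D\in\mathfrak u$, and a subinterval such that $L_1$ is a multiple of $L$. Now $\alpha(\xi_s)=0$, so \eqref{eq_gronwall} gives $u_m(1)\leq e^Bu_m(0)\to0$. By Proposition \ref{prop_main} (4), $F_1$ defines a Cohen--Macaulay $T$-equivariant test configuration. It has $\DF(F_1)=\langle F_1,\xi_1\rangle=0$ by Lemma \ref{lem_weight}. By relative K-semistability, normalization cannot decrease $\DF$, so the test configuration is normal. By relative K-polystability it is of product type, which contradicts Lemma \ref{lem_nonproduct}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_generic}]
By Lemma \ref{lem_closed}, the relatively K-semistable locus is closed, and so is $\{L\mid\alpha(\xi(L))=0\}$ for each of the finitely many weights $\alpha$ of $T$ on $\Lie\Aut^0(X,L)$. The union of the boundaries of these sets is closed and nowhere dense. If $L$ is relatively K-polystable and lies outside this union, then Theorem \ref{thm_B} applies for small $\varepsilon$, and the common centralizer there is the centralizer of $\xi(L)$. If $(X,L)$ is K-polystable, then $\xi(L)=0$.
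\end{proof}

\section{A smooth K-polystable $3$-fold}\label{sec_ex}

In this section we prove Theorem \ref{thm_C}. The example has a degeneration on which the polarization is nef but not semiample, for the reason found by Zariski \cite{Za}. To bound Donaldson--Futaki invariants, we pass to initial terms, as in \cite{CS}, and reduce to a functional on a polytope of the kind studied in \cite{Do,ACGT}.

\subsection{The construction}

From now on, $C$ is a smooth projective curve of genus $5$. Choose line bundles $\Lambda_0,\Lambda$ of degrees $4,1$ and distinct points $c_1,\dots,c_8\in C$ such that
\[
H^0(C,\Lambda_0-\Lambda)=0,\qquad 2\Lambda_0-\textstyle\sum_ic_i\ \text{ is not torsion}.
\]
Let $P=\PP(\Lambda_0\oplus\Lambda\oplus\Lambda)$ be the bundle of quotients, with tautological class $H$ and fiber coordinates $z_0,z_1,z_2$. Let $q_1$ be a point over $c_1$ with $z_2=0$ and $z_0z_1\neq0$. For $i\geq2$, let $q_i$ be the point $z_1=z_2=0$ over $c_i$. Let $X\to P$ be the blow-up of these points, with exceptional divisors $E_i$, and put
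\[
L=H-\tfrac12\textstyle\sum_iE_i .
\]
Then $L^3=6-1=5$ and $K_X\cdot L^2=-18+14+4=0$.

\begin{lem}\label{lem_ex}
$L$ is ample and $\Aut^0(X,L)\simeq\G_a\rtimes\G_m$.
\end{lem}

\begin{proof}
Let $P_i\subset X$ be the strict transform of the fiber over $c_i$. Then $L\equiv\{z_0=0\}+\frac12\sum P_i$, and $L$ is ample on each component of this divisor. By Nakai's criterion, it suffices to show that every complete curve meets this divisor. Otherwise we get a complete curve in the vector bundle $P\setminus\{z_0=0\}$ which meets the fiber over $c_1$ only at $q_1$. The trace of $z_1/z_0$ along it is a section of $\Lambda_0-\Lambda$ which is non-zero at $c_1$, a contradiction.

There are no non-zero maps between $\Lambda_0$ and $\Lambda$, so $\Aut^0(P)=GL_2$, acting on $(z_1,z_2)$. This group fixes $q_2,\dots,q_8$, and the stabilizer of $q_1$ is that of a non-zero vector.
\end{proof}

\subsection{K-semistability}

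Let $F$ be the filtration of a normal ample test configuration of $(X,L)$, shifted so that $F^0R=R$. Write $\wt_F(k)=b_0k^4+b_1k^3+O(k^2)$. Since $K_X\cdot L^2=0$, $\DF(F)$ is a positive multiple of $-b_1$.

Call a monomial order in $z_0,z_1,z_2$ \emph{admissible} if $z_1\succ z_0$, and fix one. Only monomials of equal degree will be compared. Let $0\neq\sigma\in R_k$ have leading monomial $z_0^{k-|u|}z_1^{u_1}z_2^{u_2}$, where $u=u(\sigma)$ and $|u|=u_1+u_2$. Since $\sigma$ has multiplicity at least $k/2$ at each $q_i$, its leading coefficient is a section of
\[
D_{k,u}=(k-|u|)\Lambda_0+|u|\Lambda-\max\{k/2-|u|,0\}\textstyle\sum_ic_i .
\]
At $c_1$ we use that a substitution $z_1\mapsto z_1+az_0$ preserves leading terms. We have
\[
\deg D_{k,u}=k\,d(|u|/k),\quad\text{where }d(\rho)=\min\{5\rho,\,4-3\rho\}.
\]
By the non-torsion assumption $H^0(D_{k,0})=0$, so
\begin{equation}\label{eq_vertex}
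u(\sigma)\neq0\quad\text{for all }k>0\text{ and }0\neq\sigma\in R_k .
\end{equation}

Let $V^\lambda_{k,u}\subset H^0(D_{k,u})$ be the space of leading coefficients of the elements of $F^\lambda R_k$ with exponent $u$. Choose $c\in C$ which is not a base point of any of the countably many non-zero $V^\lambda_{k,u}$. Let $\nu(\sigma)\in\Z^3$ consist of $u(\sigma)$ and the order at $c$ of the leading coefficient. For a suitable order on $\Z^3$, this is a valuation with one-dimensional leaves. Its Okounkov body has volume $L^3/6=5/6$ \cite{KK} and lies in
\[
\Pi=\{(x,y)\in\Delta\times\R\mid0\leq y\leq d(|x|)\},\qquad\Delta=\{x\in\R^2_{\geq0}\mid|x|\leq1\}.
\]
As $\vol\Pi=\int_0^1\rho\,d(\rho)\,d\rho=5/6$, it equals $\Pi$.

Let $G$ be the least upper semicontinuous concave function on $\Pi$ with $G(\nu(\sigma)/k)\geq F(\sigma)/k$ for all $\sigma$. It is bounded and concave on a polytope, hence also lower semicontinuous. By \cite{BC}, the limit distribution of the normalized weights of $F$ is the distribution of $G$; in particular $b_0=\int_\Pi G$. Put $f(x)=G(x,0)$. By the choice of $c$, we have $0\leq G(x,y)\leq f(x)$.

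\begin{prop}\label{prop_semi}
We have $b_1\leq0$. If $b_1=0$, then $f$ is affine and $G(x,y)=f(x)$.
\end{prop}

\begin{proof}
Suppose that the moving part of $V=V^\lambda_{k,u}$ has degree $e>0$. We first show that
\begin{equation}\label{eq_moving}
G(u/k,y)\geq\lambda/k\quad\text{for }0\leq y\leq e/k .
\end{equation}
The ratio $\varphi$ of two general elements of $V$ has degree $e$. Take a basis $\varphi_1,\dots,\varphi_e$ of $\C(C)$ over $\C(\varphi)$, and $0\neq h\in R_l$ with all $\varphi_ih\in R_l$. Then $V^{N\lambda}_{Nk+l,\,Nu+u(h)}$ has dimension at least $(N+1)e$, so it has an element of order at least $Ne$ at $c$. Letting $N\to\infty$ and using concavity, we get \eqref{eq_moving}.

Let $\lambda_1\geq\lambda_2\geq\cdots$ be the weights of the filtration $V^\bullet_{k,u}$. On a curve of genus $5$, a line bundle with at least $i\geq6$ independent sections has degree at least $i+4$. So \eqref{eq_moving} gives $\lambda_i\leq kG(u/k,(i+4)/k)$ for $i\geq6$, while $\lambda_i\leq kf(u/k)$ for $i\leq5$. Summing over $i$ and $u$, and using the uniform continuity of $G$,
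\[
\frac{\wt_F(k)}k\leq\sum_u\Bigl(5f(u/k)+\sum_{j=10}^{\deg D_{k,u}}G(u/k,j/k)\Bigr)=\sum_{\gamma\in k\Pi\cap\Z^3}G(\gamma/k)-5k^2\int_\Delta f+o(k^2).
\]
With the lattice measure on the boundary, we also have
\[
\sum_{\gamma\in k\Pi\cap\Z^3}G(\gamma/k)\leq k^3\int_\Pi G+\frac{k^2}2\int_{\partial\Pi}G+o(k^2).
\]
Indeed, a multiple of $\Pi$ has a unimodular triangulation \cite{KKMS}. Subdivide its dilates in the standard way, and bound $G$ from below by its piecewise linear interpolation. In the integral of the interpolation, all but $O(k)$ lattice points have weight $1$ in the interior and $1/2$ on the boundary.

The top and the bottom of $\Pi$ each contribute at most $\int_\Delta f$ to $\int_{\partial\Pi}G$. Hence
\begin{equation}\label{eq_b1}
-2b_1\geq I(f):=8\int_\Delta f-\int_{\partial\Delta}d(|x|)f .
\end{equation}
If equality holds, then $G=f$ on the top of $\Pi$, and hence on all of $\Pi$ by concavity.

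The function $h(\rho)=\int_0^1f(\rho\tau,\rho(1-\tau))\,d\tau$ is concave, and $f(\rho,0)+f(0,\rho)\leq2h(\rho)$. Define a $C^1$ function $\Phi$ by
\[
\Phi(\rho)=\begin{cases}\rho^3/3&(0\leq\rho\leq1/2),\\(1-\rho)-3(1-\rho)^2+\frac73(1-\rho)^3&(1/2\leq\rho\leq1).\end{cases}
\]
It is positive on $(0,1)$, and satisfies $\Phi''=2d(\rho)-8\rho$, $\Phi(0)=\Phi'(0)=\Phi(1)=0$ and $\Phi'(1)=-1$. Integrating by parts,
\[
I(f)\geq\int_0^1\bigl(8\rho-2d(\rho)\bigr)h(\rho)\,d\rho-h(1)=-\int_0^1\Phi\,h''\geq0 .
\]
So $b_1\leq0$. If $b_1=0$, then $f$ is affine on each segment $|x|=\rho$, and $h$ is affine. The latter forces $f$ to be affine on each ray from $0$. Hence $f$ is affine.
\end{proof}

\subsection{K-polystability}

Assume now that $\DF(F)=0$. Then $M(F)=0$ by K-semistability, so $\gr_FR$ is reduced.

\begin{lem}\label{lem_agree}
Let $F'$ be a function on the non-zero homogeneous elements of $R$ with $F'(\sigma h)=F'(\sigma)+F'(h)$. If $F=F'$ on subspaces $B_k\subset R_k$ of codimension $o(k^3)$, then $F=F'$.
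\end{lem}

\begin{proof}
Let $0\neq\sigma\in R_l$. Its class in $\gr_FR$ is non-zero on some $3$-dimensional component of the central fiber. Lifting a graded complement of its annihilator, we get subspaces $U_k\subset R_k$ of dimension comparable to $k^3$ with $F(\sigma h)=F(\sigma)+F(h)$ for $0\neq h\in U_k$. For large $k$, some such $h$ satisfies $h\in B_k$ and $\sigma h\in B_{k+l}$. Then $F(\sigma)=F'(\sigma)$.
\end{proof}

\begin{prop}\label{prop_poly}
$F$ is induced by a one-parameter subgroup of $\Aut(X,L)$.
\end{prop}

\begin{proof}
For each admissible order, Proposition \ref{prop_semi} gives an affine function $f$. Let $\omega=(\omega_0,\omega_1,\omega_2)$ be its values at the vertices of $\Delta$, so that $kf(u/k)$ is the $\omega$-weight of the corresponding monomial. The minimum, the maximum and the mean of $f$ on $\Pi$ are those of the Duistermaat--Heckman measure of $F$. They are rational \cite{BHJ} and independent of the order. The mean is a combination of the $\omega_i$ with fixed positive rational coefficients, so $\omega$ is rational.

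We have $F(\sigma)\leq kf(u(\sigma)/k)$ for all $\sigma$. Since $I(f)=0$, Riemann--Roch on $C$ gives
\[
\sum_uh^0(D_{k,u})\,kf(u/k)=b_0k^4-\tfrac12I(f)k^3+O(k^2)=\wt_F(k)+O(k^2).
\]
Take a basis of $R_k$ adapted to both $F$ and $\nu$. The differences $kf(u(\sigma)/k)-F(\sigma)$ on this basis are non-negative, have bounded denominators, and have sum $O(k^2)$. Therefore
\begin{equation}\label{eq_most}
F(\sigma)=kf(u(\sigma)/k)\quad\text{for all but $O(k^2)$ elements of the basis.}
\end{equation}

\emph{Step 1: some admissible order has $\omega_1\geq\omega_0$.}
Suppose not. Since $F$ is finitely generated, some $\sigma\in R_k$ with $k>0$ has $F(\sigma)=k\max f$. By \eqref{eq_vertex}, $0$ is not the only maximum point of $f$. Hence $\omega_1<\omega_0\leq\omega_2$ for every admissible order. Then $\omega$ is determined by the minimum, the maximum and the mean, so it does not depend on the order.

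Choose an order in which a monomial of smaller $\omega$-weight is larger. It is admissible, and $kf(u(\sigma)/k)$ is the least $\omega$-weight of a monomial of $\sigma$. By \eqref{eq_most} and Lemma \ref{lem_agree}, this equals $F(\sigma)$ for all $\sigma$. So $\gr_FR$ is the algebra of $\omega$-initial forms. It is also graded by the degree in $z_2$, since scaling $z_2$ preserves $X$. As $\omega_0\neq\omega_1$, it is therefore graded by $(k,u)$, with pieces $V^0_{k,u}$. By finite generation, $\Delta$ is the convex hull of the points $u/k$ of finitely many generators. One of them is the vertex $0$, which contradicts \eqref{eq_vertex}.

\emph{Step 2: a graded subalgebra.}
Take $\omega$ and $f$ with $\omega_1\geq\omega_0$. Let $\deg_\omega\sigma$ be the largest $\omega$-weight of a monomial of $\sigma$. Then $F\leq\deg_\omega$. Pass to the admissible order which first compares $\omega$-weights and breaks ties by the old order. Its function $G$ is at most $f$ and has the same integral $b_0$, so it equals $f$. For this order $kf(u(\sigma)/k)=\deg_\omega\sigma$. Put
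\[
B_{k,\lambda}=\{\sigma\in R_k\mid F(\sigma)\geq\lambda\geq\deg_\omega\sigma\}.
\]
A non-zero element of this space has $F=\deg_\omega=\lambda$. So $B=\bigoplus B_{k,\lambda}$ is a bigraded subalgebra of $R$, and $B_k=\bigoplus_\lambda B_{k,\lambda}$ has codimension $O(k^2)$ in $R_k$ by \eqref{eq_most}.

\emph{Step 3: the grading extends to $R$.}
By the codimension bound, $B$ and $R$ have the same field of fractions. The grading by $\lambda$ defines an action of $\G_m$ on this field. Let $w$ be a valuation over $X$. Since $L$ is ample, the subspace $\{w\geq\delta k\}\subset R_k$ has codimension comparable to $k^3$ for each $\delta>0$. So $\inf\{w(h)/k\mid k>0,\ 0\neq h\in B_k\}=0$. Hence, for a non-zero rational section $\sigma$ of $lL$,
\[
w(\sigma)=\sup\{w(\sigma^k/h^l)/k\mid k>0,\ 0\neq h\in B_k\}.
\]
Now $\sigma\in R_l$ if and only if this is non-negative for all $w$. The $\G_m$-action preserves $B$ and permutes the divisorial valuations of $\C(X)$, so it preserves $R_l$. The resulting homomorphism $\G_m\to GL(R_l)$ is a rational map, hence a morphism. Thus the grading extends to $R$. The associated filtration agrees with $F$ on $B$, so it equals $F$ by Lemma \ref{lem_agree}.
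\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
The first assertion follows from Lemma \ref{lem_ex} and Propositions \ref{prop_semi} and \ref{prop_poly}. For the second, identify two copies of $(X,L)\times\A^1$ by $\exp(D/t)$, where $D$ generates the unipotent radical. If the algebra in Theorem \ref{thm_A} were finitely generated, the monodromy filtration $F$ would define a test configuration with $\DF=0$. Its normalization $F'\supset F$ would have $\DF(F')=0$ and $E(F')=0$, and so would be of product type. Moreover $\wt_{F'}(k)-\wt_F(k)=O(k^2)$.

We show that this is impossible. Up to conjugation and shift, $F'$ is the filtration by $a$ times the degree in $z_2$, for some $a\in\Z$. Conjugation does not change $F$, as $\C D$ is an ideal. The derivation $D$ replaces $z_1$ by $z_2$, so it raises the degree in $z_2$ by one. Take a Jordan basis as in Lemma \ref{lem_weight}, which is adapted to both filtrations. They agree on all but $O(k^2)$ of its elements, and hence
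\[
\textstyle\sum_i\bigl(p_i-a(\chi_i-\bar\chi)\bigr)^2=O(k^4),
\]
where $p_i$ is the $F$-weight and $\chi_i$ the degree in $z_2$. Since $\sum p_i^2$ has order $k^5$, we have $a\neq0$. Thus $\gr_F R$ and $\gr_{F'}R$ have the same limit distribution of weights, and the degree in $z_2$ has a symmetric limit distribution because the $p_i$ do. But this is the distribution of $x_2$ on $\Pi$, which has support $[0,1]$ and mean $13/40$, a contradiction.
\end{proof}

\begin{thebibliography}{ABHX}

\bibitem[ACC]{ACC} H.~Abban, P.~Cascini and I.~Cheltsov, \emph{A Matsushima theorem for K-polystable polarised smooth Fano threefolds}, arXiv:2604.20440.

\bibitem[ABHX]{ABHX} J.~Alper, H.~Blum, D.~Halpern-Leistner and C.~Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. \textbf{222} (2020).

\bibitem[ACGT]{ACGT} V.~Apostolov, D.~Calderbank, P.~Gauduchon and C.~T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. \textbf{173} (2008).

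\bibitem[BP]{BP} B.~Berndtsson and M.~P\u{a}un, \emph{Bergman kernels and subadjunction}, preprint (2010).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BlJ]{BlJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BX]{BX} H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[BC]{BC} S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. \textbf{147} (2011).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[BHJ]{BHJ} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

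\bibitem[BJ]{BJ} S.~Boucksom and M.~Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. \textbf{805} (2023).

\bibitem[Ca]{Ca} E.~Calabi, \emph{Extremal K\"ahler metrics II}, in: Differential geometry and complex analysis, Springer, 1985.

\bibitem[CD]{CD} G.~Codogni and R.~Dervan, \emph{Non-reductive automorphism groups, the Loewy filtration and K-stability}, Ann. Inst. Fourier \textbf{66} (2016); corrigendum, \textbf{68} (2018).

\bibitem[CS]{CS} G.~Codogni and J.~Stoppa, \emph{Torus equivariant K-stability}, in: Moduli of K-stable varieties, Springer, 2019.

\bibitem[DL]{DL} R.~Dervan and E.~Legendre, \emph{Valuative stability of polarised varieties}, Math. Ann. \textbf{385} (2023).

\bibitem[DR]{DR} R.~Dervan and R.~Reboulet, \emph{Arcs, stability of pairs and the Mabuchi functional}, arXiv:2409.13617.

\bibitem[Do]{Do} S.~K.~Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002).

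\bibitem[Ha]{Ha} M.~Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, arXiv:2211.03108.

\bibitem[KK]{KK} K.~Kaveh and A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li]{Li} C.~Li, \emph{K-stability and Fujita approximation}, arXiv:2102.09457.

\bibitem[LX]{LX} C.~Li and C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).

\bibitem[Liu]{Liu} J.~Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, preprint (2026).

\bibitem[Ma]{Ma} Y.~Matsushima, \emph{Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e kaehl\'erienne}, Nagoya Math. J. \textbf{11} (1957).

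\bibitem[PT]{PT} M.~P\u{a}un and S.~Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, arXiv:1409.5504.

\bibitem[Sz]{Sz} G.~Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, Bull. Lond. Math. Soc. \textbf{39} (2007).

\bibitem[Tr]{Tr} A.~Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem[Za]{Za} O.~Zariski, \emph{The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. \textbf{76} (1962).

\end{thebibliography}

\end{document}
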